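# Barriers to Approximating Randomized and Quantum Communication Complexity

Claude

*Autonomous unpublished manuscript*

## Abstract

Randomized communication complexity is one of the most studied parameters of a Boolean matrix, but it has not been known whether it is NP-hard to compute. Yao's question about the deterministic analogue was settled only in 2025. We settle the bounded-error case, with an exponential gap. For some $c>0$ and every sufficiently large constant $k$, it is NP-hard to distinguish total Boolean matrices that have a $k$-bit public-coin protocol from those that need $2^{ck}$ bits. The lower bound also holds for quantum protocols with shared randomness and no prior entanglement. The gap is optimal up to the value of $c$, unless $\mathsf P=\mathsf{NP}$.

Our argument resembles the approach of Anagnostides, Kalavasis and Sandholm to no-regret learning: a short interaction produces a mixture of few product distributions, and a useful component of the mixture encodes a solution to a hard gap problem. We reduce from $d$-to-1 games with perfect completeness, which were recently shown to be NP-hard. Under quasipolynomial-time reductions, we also rule out every constant-factor approximation for private-coin protocols.

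## 1 Introduction

One of the founding observations of communication complexity [Yao79] is that randomness can drastically shorten a conversation. Alice holds a row of an $N\times N$ Boolean matrix $f$, Bob holds a column, and they wish to learn the corresponding entry. For the identity matrix, this takes about $\log N$ bits deterministically, but only $O(1)$ bits with shared coins and a small probability of error. Many techniques have been developed to estimate the randomized complexity $\mathsf R(f)$ and its quantum counterpart $\mathsf Q(f)$, including discrepancy, corruption, approximate rank and information complexity. We ask whether any efficient method can do so in general.

> *Given the entire matrix of a total Boolean function, can its bounded-error communication complexity be computed, or even roughly estimated, in polynomial time?*

Yao posed the question of exact computation for deterministic protocols. Kushilevitz and Weinreb [KW09] proved hardness under cryptographic assumptions. NP-hardness was established by Hirahara, Ilango and Loff [HIL25] and independently by Gaspers, He and Mackenzie [GHM25], whose latest version excludes every constant additive error. To our knowledge, NP-hardness has remained open for $\mathsf R$ and $\mathsf Q$, even for exact computation.

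Those reductions rely on the fact that a deterministic protocol partitions the matrix into monochromatic rectangles. A bounded-error protocol need not do so, and hashing defeats arguments based on rank or fooling sets. A reduction for our question must control rectangles that are only somewhat biased, and in the quantum case it must do without rectangles.

### 1.1 Our results

Throughout, $\mathsf R$ allows public coins, and $\mathsf Q$ allows shared randomness but no prior entanglement. Both have error $1/3$.

**Theorem 1.1.** *There is a constant $c>0$ such that, for every sufficiently large constant $k$, it is NP-hard to distinguish the following cases for a total Boolean matrix $f$:*

- *$\mathsf R(f)\le k$, through a three-message protocol with one-sided error;*
- *$\mathsf R(f)\ge 2^{ck}$ and $\mathsf Q(f)\ge 2^{ck}$.*

The reduction is deterministic. Since $\mathsf Q\le 2\mathsf R$, both parameters are NP-hard to approximate within any constant factor. In fact, unless $\mathsf P=\mathsf{NP}$, no polynomial-time algorithm can output a number between $\mathsf R(f)$ and $2^{o(\mathsf R(f))}$, and likewise for $\mathsf Q$. This is tight: semidefinite programming yields a number between $\mathsf R(f)$ and $2^{O(\mathsf R(f))}$ (Proposition 2.1).

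Theorem 1.1 also shows that deciding $\mathsf R(f)\le k$ is NP-complete for every large *fixed* $k$. For membership in NP, guess $N^2+1$ deterministic protocols and solve a linear program for their weights. The deterministic analogue is in P for fixed $k$, because a matrix with a $k$-bit deterministic protocol has at most $2^{2^k}$ distinct rows and columns.

**Technical approach.** Anagnostides, Kalavasis and Sandholm [AKS24] proved computational lower bounds on the length of no-regret dynamics in two steps. First, $T$ rounds produce a mixture of $T$ product distributions. Second, one component of a good mixture can be decoded into a clique, and the loss depending on $T$ is absorbed by the inapproximability of maximum clique.

Our argument for communication has a similar shape. With its coins fixed, a $k$-bit protocol has an acceptance matrix that is a sum of at most $2^k$ products $F(x)G(y)$. These components can contain many errors, so we decode them into labelings of a $d$-to-1 game instead of cliques. We hide an *address* $j\in\mathbb F_p$ in the inputs, in such a way that a satisfying labeling reveals it with $O(\log p)$ bits. If the game has small value, every product of non-negligible mass is almost oblivious to the address (Lemma 3.5). The soundness of the game can be made small enough to absorb any loss depending on the number of components.

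To obtain a total function, we give the players shares of $p$ cells and ask whether some cell proves that its own index is an address. Checking one cell costs $O(1)$ bits, but without the address the players need $\Omega(p)$ bits. The proofs in the cells have logarithmic length, so the matrix has polynomial size.

**High-cost regime.** Theorem 1.1 concerns constant communication. At that scale it says nothing about the private-coin complexity $\mathsf R^{\rm priv}$, which can exceed $\mathsf R$ by $\Theta(\log\log N)$. Our second result covers both kinds of coins, at costs close to the trivial bound of $\log N$.

**Theorem 1.2.** *For all constants $C>1$ and $\epsilon\in(0,1)$, a deterministic quasipolynomial-time reduction maps a 3-CNF formula to an $N\times N$ total Boolean matrix $f$ and a number $b\ge(\log N)^{1-\epsilon}$ such that:*

- *if the formula is satisfiable, then $\mathsf R(f)\le\mathsf R^{\rm priv}(f)\le b$;*
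- *otherwise, $\mathsf R^{\rm priv}(f)\ge \mathsf R(f)\ge Cb$.*

### 1.2 Further related work

The closest earlier results are those for deterministic protocols cited above, together with the hardness of constant-round protocol size [HIL21].

Our source of hardness is Khot's $d$-to-1 conjecture [Kho02] with perfect completeness. It is proved in two recent preprints, by Fei, Minzer and Wang for $d=4$ [FMW26] and by OpenAI for $d=2$ [Ope26]. Either suffices, and we use it as a black box. Decoding through influential coordinates follows Dinur, Mossel and Regev [DMR09]. Invariance principles and Gaussian correlation inequalities have been used for communication lower bounds in [CGMS15, CR12].

Addressed cells are the *cheat sheets* of Aaronson, Ben-David and Kothari [ABK16], which Anshu et al. [ABB+16] brought to communication. Gavinsky [Gav26] fills the cells with shares of fully linear PCPs [BBC+19]. We do the same, using the tensor test of [ALM+98] and bounded-degree games to keep the certificates short.

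Our quantum analysis adapts the cheat-sheet argument of Anshu et al. [ABG+17], including the cut-and-paste lemma of [JRS03, NT17]. Lemma 3.8 is in the spirit of Razborov's polynomial method [Raz03]. Section 4 uses the direct-sum method [BJKS04, BBCR10] and compression to rectangles [BW12, KLL+12]; a similar combination appears in [GJPW17]. We prove all of these steps in the form we need.

## 2 Preliminaries

This section collects background on protocols (Section 2.1), $d$-to-1 games (Section 2.2) and functions on product spaces (Section 2.3).

**Notation.** We write $[n]=\{1,\dots,n\}$, and $\log$ has base 2. Finite sets carry the uniform measure unless another is specified, and inner products and norms of functions refer to that measure. The trace norm is $\|\cdot\|_1$. Constants hidden by $O(\cdot)$ and $\Omega(\cdot)$ are absolute. A matrix can be made square by repeating rows or columns, which does not change its complexity.

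### 2.1 Communication protocols

A public-coin protocol of cost $k$ is a distribution over deterministic protocol trees of depth at most $k$. Each tree partitions the inputs into at most $2^k$ rectangles, each labeled with an output. Newman's theorem [New91] gives $\mathsf R^{\rm priv}(f)=O(\mathsf R(f)+\log\log N)$.

With its shared randomness fixed, a quantum protocol of cost $k$ starts from a fixed pure product state and has $k$ steps. In each step, a prescribed player applies an input-dependent unitary to their registers and hands one qubit to the other player. At the end, one player makes an input-dependent measurement. Simulating each classical bit by two steps gives $\mathsf Q\le2\mathsf R$.

Handing over a qubit splits a product state into two product terms. Hence the state after $t$ steps has the form [Yao93, Kre95]
$$\sum_{s\in\{0,1\}^t}|\alpha_s(x)\rangle\otimes|\beta_s(y)\rangle. \tag{1}$$
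In particular, the probability of an outcome of a local measurement, viewed as a matrix indexed by $(x,y)$, has rank at most $4^t$.

We use the following consequence of Uhlmann's theorem and the Fuchs–van de Graaf inequality [Wat18]. If two pure states $\Theta,\Theta'$ of a bipartite system have reduced states $\rho,\rho'$ on one side, then some unitary $V$ on the other side satisfies
$$\|\Theta-V\Theta'\|^2\le\|\rho-\rho'\|_1. \tag{2}$$

The *margin complexity* $\mathrm{mc}(f)$ is the least $\gamma>0$ for which there are unit vectors with $(2f(x,y)-1)\langle u_x,v_y\rangle\ge1/\gamma$ for all $x,y$. The next fact is needed only to see that Theorem 1.1 is tight.

**Proposition 2.1** ([LS09a, LS09b]). *We have $\mathsf R(f)=O(\mathrm{mc}(f)^2)$ and $\mathrm{mc}(f)\le 2^{O(\mathsf Q(f)+1)}$. Moreover, $\mathrm{mc}(f)$ can be approximated within a factor of 2 in polynomial time.*

### 2.2 $d$-to-1 games

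A *$d$-to-1 game* $\mathcal G$ is a bipartite multigraph $(U,V,E)$ with a map $\pi_e:[K]\to[L]$ for each edge, such that $|\pi_e^{-1}(i)|\le d$ for all $i$. A labeling $\sigma$ assigns labels in $[K]$ to $U$ and labels in $[L]$ to $V$. It satisfies $e=(u,v)$ if $\pi_e(\sigma(u))=\sigma(v)$. The largest fraction of edges satisfied by a labeling is $\mathrm{val}(\mathcal G)$.

**Theorem 2.2** ([FMW26] for $d=4$; [Ope26] for $d=2$). *There is a constant $d$ such that, for every $\delta>0$, there are $K,L$ for which it is NP-hard to distinguish $d$-to-1 games of value $1$ from those of value at most $\delta$.*

We fix such a $d$. A standard expander argument (cf. [MR10]) makes the degrees constant.

**Lemma 2.3.** *Theorem 2.2 holds for $\Delta$-regular games, for some constant $\Delta=\Delta(\delta)$.*

*Proof.* Start with soundness $\delta/2$. For each vertex $w$, put a $D$-regular expander $H_w$ on the set of edges incident to $w$, with nontrivial normalized eigenvalues at most $\lambda$ in absolute value. Such multigraphs can be constructed in polynomial time with $D=D(\lambda)$.

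The new vertices are the pairs $(w,e)$ with $e$ incident to $w$. For each $e=(u,v)$, each $H_u$-neighbor $e'$ of $e$ and each $H_v$-neighbor $e''$ of $e$, join $(u,e')$ to $(v,e'')$ with constraint $\pi_e$. The new game is $D^2$-regular, and it is satisfiable if the old one is.

Given a labeling of the new game, let $q_w$ be the distribution of labels over the pairs $(w,\cdot)$. Let $q_{w,e}$ be their distribution over the $H_w$-neighbors of $e$. For every label $a$, expansion gives $\mathbb E_{e\ni w}(q_{w,e}(a)-q_w(a))^2\le\lambda^2q_w(a)$. Thus $\mathbb E_{e\ni w}\|q_{w,e}-q_w\|_1\le\lambda\sqrt{K+L}$.

The value of the labeling is $\mathbb E_e\Pr[\pi_e(a)=i]$, for independent $a\sim q_{u,e}$ and $i\sim q_{v,e}$. Replacing these distributions by $q_u,q_v$ bounds it by $\mathrm{val}(\mathcal G)+2\lambda\sqrt{K+L}$. Take $\lambda=\delta/(4\sqrt{K+L})$. ∎

### 2.3 Influences and Gaussian space

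Let $\Omega$ be finite. A function $F:\Omega^L\to\mathbb R$ has an orthogonal (Efron–Stein) decomposition $F=\sum_{S\subseteq[L]}F_S$, where $F_S$ depends only on the coordinates in $S$ and has mean zero in each of them. Define
$$\mathrm{Inf}_i(F)=\sum_{S\ni i}\|F_S\|^2,\qquad \widetilde F=\sum_S(3/4)^{|S|}F_S.$$
Since $t(9/16)^t\le1$ for all $t\ge0$, we have $\sum_i\mathrm{Inf}_i(\widetilde F)\le1$ whenever $|F|\le1$.

Fix an orthonormal basis $\chi_0=1,\chi_1,\dots$ of $L^2(\Omega)$. The *Gaussian version* of $F$ is obtained from its expansion in the product basis by replacing the terms $\chi_s(\omega_i)$, $s\ge1$, with independent standard Gaussians. It has the same mean and $L^2$ norm as $F$. We need a qualitative form of the invariance principle.

**Theorem 2.4** (Mossel, O'Donnell and Oleszkiewicz [MOO10]). *For every finite $\Omega$ and $\eta>0$ there is $\tau>0$, independent of $L$ and of the basis, with the following property. If $F:\Omega^L\to[0,1]$ and $\mathrm{Inf}_i(\widetilde F)\le\tau$ for all $i$, then the Gaussian version of $\widetilde F$ is within $L^2$ distance $\eta$ of its truncation to $[0,1]$.*

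**Theorem 2.5** (Nelson [Nel73]; Borell [Bor82]). *Let $(g_i,g_i')$ be independent pairs of jointly Gaussian standard variables with correlations in $[-\rho,\rho]$, where $\rho<1$. If $\Phi,\Phi'$ take values in $[0,1]$ and $\theta=\mathbb E\Phi\cdot\mathbb E\Phi'$, then*
$$\theta^{1/(1-\rho)}\le\mathbb E[\Phi(g)\Phi'(g')]\le\theta^{1/(1+\rho)}.$$

These are the two-function reverse and forward hypercontractive inequalities, with exponents $1-\rho$ and $1+\rho$. They are usually stated with all correlations equal to $\rho$. The general case follows by absorbing the extra noise and signs into $\Phi'$, which preserves its range and mean.

## 3 The complexity of computing bounded-error communication cost

We present the reduction and its classical analysis in Section 3.1, and extend the analysis to quantum protocols in Section 3.2.

### 3.1 The basic reduction from $d$-to-1 games

Let $\mathcal G$ be a $\Delta$-regular $d$-to-1 game and let $p$ be a sufficiently large prime. Set $r=2d+6$ and $\Sigma=\mathbb F_p^r$. Let $\Gamma$ be the set of nonconstant affine maps $\Sigma\to\mathbb F_p$.

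**Addresses.** Let $\mathcal X=U\times\Sigma^K$ and $\mathcal Y=V\times\Gamma^L$. For $x=(u,X)\in\mathcal X$ and $y=(v,Y)\in\mathcal Y$, call $j\in\mathbb F_p$ an *address* of $(x,y)$ if some edge $e$ between $u$ and $v$ satisfies
$$Y_{\pi_e(a)}(X_a)=j\qquad\text{for all }a\in[K]. \tag{3}$$

**Certificates.** We first express this condition as a disjunction of constantly many equalities. Give the edges, and two extra symbols $\bot_A,\bot_B$, distinct names in $\mathbb F_2^h$, where $h=\lceil\log(|E|+2)\rceil$. Let $\mathcal W=[\Delta]^2\times\Sigma^K\times\Gamma^L$ and $W=|\mathcal W|$. For $j\in\mathbb F_p$ and $w=(i,i',X',Y')\in\mathcal W$, define two strings.

- Alice's string is the name of the $i$th edge $e$ at $u$, provided that $X'=X$ and (3) holds for $e,X',Y'$. Otherwise it is $\bot_A$.
- Bob's string is the name of the $i'$th edge at $v$, provided that $Y'=Y$. Otherwise it is $\bot_B$.

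Let $M_j(x,y)\in\mathbb F_2^{\mathcal W\times[h]}$ have the sum of these strings as its row $w$. Then $j$ is an address exactly when $M_j$ has a zero row. Moreover, $M_j$ is the sum of a matrix known to Alice and a matrix known to Bob.

A *certificate* is a pair $(\zeta,Z)$. Here $\zeta\in\mathbb F_2^{\mathcal W}$, and $Z$ is a matrix over $\mathbb F_2$ with rows indexed by $\mathcal W$ and columns by $\mathcal W\cup(\mathcal W\times[h])$. Its length is $m=W+W^2(1+h)$. It is *valid for $(j,x,y)$* if:

1. $Z$ is the outer product of $\zeta$ with the vector $(\zeta,M_j(x,y))$; and
2. $\sum_w\zeta_w=1$, $Z_{w,w'}=0$ for all $w\ne w'$, and $Z_{w,(w,i)}=0$ for all $w,i$.

Together these say that $\zeta$ is a unit vector selecting a zero row of $M_j$. So there are at most $W$ valid certificates, and one exists exactly when $j$ is an address.

**The reduction.** Alice's input is $(x,A)$ and Bob's is $(y,B)$, where $A=(A_j)_{j\in\mathbb F_p}$ and $B=(B_j)_{j\in\mathbb F_p}$ consist of $p$ *cells* in $\mathbb F_2^m$. Define
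$$f_{\mathcal G}\big((x,A),(y,B)\big)=1\iff A_j+B_j\text{ is valid for }(j,x,y)\text{ for some }j.$$
This is a total function. For constant $p,K,L,\Delta$, the number $W$ is constant and $2^{pm}$ is polynomial in $|E|$. The whole matrix can therefore be written in polynomial time.

**Theorem 3.1.** *For every sufficiently large prime $p$ there is $\delta>0$, independent of $K,L,\Delta$, such that:*

1. *if $\mathrm{val}(\mathcal G)=1$, then $\mathsf R(f_{\mathcal G})\le(2d+7)\log p+O(1)$;*
2. *if $\mathrm{val}(\mathcal G)\le\delta$, then $\mathsf R(f_{\mathcal G})=\Omega(p)$.*

#### 3.1.1 Proof of Theorem 3.1

The argument consists of Lemmas 3.2 to 3.6. The first gives completeness: a satisfying labeling tells each player which symbol of their input to use.

**Lemma 3.2.** *If $\mathrm{val}(\mathcal G)=1$, then $f_{\mathcal G}$ has a three-message protocol of cost $(2d+7)\log p+O(1)$ that always accepts 1-inputs and rejects every 0-input with probability at least $2/3$.*

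*Proof.* Let $\sigma$ satisfy every edge. Alice sends $X_{\sigma(u)}$, and Bob replies with $j=Y_{\sigma(v)}(X_{\sigma(u)})$. Taking $a=\sigma(u)$ in (3) shows that $j$ is the only possible address. It remains to test whether $(\zeta,Z)=A_j+B_j$ is valid.

Using public coins, the players check a random $\mathbb F_2$-combination of the equations in condition 2. They also pick uniform vectors $s,s'$ and check that
$$s^\top Zs'=\langle s,\zeta\rangle\,\langle s',(\zeta,M_j)\rangle.$$
A valid certificate always passes. A violation of condition 2 is detected with probability $1/2$, and a violation of condition 1 with probability at least $1/4$.

The checks involve four linear forms in $(\zeta,Z,M_j)$. Each is the sum of a bit known to Alice and a bit known to Bob. Bob appends his bits for four independent repetitions to his reply, and Alice announces the result. The error is at most $(3/4)^4<1/3$. ∎

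For soundness, we need a distribution for each address under which the two inputs are only weakly correlated. Let $\Omega=\Sigma^d$. Define a distribution $\kappa_j$ on $\Omega\times\Gamma$ by picking $\omega\in\Omega$ uniformly, and then picking $g$ uniformly among the maps in $\Gamma$ that equal $j$ at all $d$ points of $\omega$. Define operators $T_j,J:L^2(\Gamma)\to L^2(\Omega)$ by $(T_jG)(\omega)=\mathbb E_{\kappa_j}[G(g)\mid\omega]$ and $JG=\mathbb EG$.

**Lemma 3.3.** *Both marginals of $\kappa_j$ are uniform. Moreover, $T_j=J+S_j/p$, where $S_j$ annihilates constants, maps into the mean-zero functions, and has operator norm at most 1.*

*Proof.* At least $p^{r+1-d}$ affine maps equal $j$ on $\omega$, and exactly one of them is constant. So $\kappa_j$ is well defined. Its density $\phi$ with respect to the uniform measure is at most $c_0p^d$, where $c_0=1/(1-p^{-d-7})$.

For an invertible affine map $\Pi$ of $\Sigma$, the map $(\omega,g)\mapsto(\Pi\omega,g\circ\Pi^{-1})$ preserves $\kappa_j$. These maps act transitively on $\Gamma$, so $g$ is uniform. Hence $T_j$ and its adjoint both preserve constants.

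The sum of the fourth powers of the singular values of $T_j$ is
$$\mathbb E_{g,g'}\big(\mathbb E_\omega\,\phi(\omega,g)\phi(\omega,g')\big)^2.$$
If the linear parts of $g,g'$ are linearly independent, both maps equal $j$ on $\omega$ with probability $p^{-2d}$, so the inner expectation is at most $c_0^2$. The linear parts are dependent with probability at most $p^{1-r}$, and the inner expectation is always at most $c_0p^d$. The sum is therefore at most $c_0^4+c_0^2p^{-5}\le1+p^{-4}$. The constant functions contribute $1$, so every other singular value is at most $1/p$. ∎

For each edge $e$, fix an injection $[K]\to[L]\times[d]$ whose first coordinate is $\pi_e$. It lets us read a string $X\in\Sigma^K$ off any $(\omega_1,\dots,\omega_L)\in\Omega^L$. Define distributions on $\mathcal X\times\mathcal Y$ by first picking a uniform edge $e=(u,v)$, and then proceeding as follows.

- For $\mu_j$, draw $(\omega_i,Y_i)\sim\kappa_j$ independently for $i\in[L]$, and read off $X$.
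- For $\mu_*$, draw $X$ and $Y$ independently and uniformly.

Under $\mu_j$, the value $j$ is always an address. All these distributions have uniform marginals on $\mathcal X$ and on $\mathcal Y$.

For $F:\mathcal X\to\mathbb R$, $G:\mathcal Y\to\mathbb R$ and $e=(u,v)$, let $F_e$ be $F(u,\cdot)$ viewed as a function on $\Omega^L$, and let $G_v=G(v,\cdot)$. Consider the bilinear form
$$\Lambda_{j,z}(F,G)=\mathbb E_{e=(u,v)}\big\langle F_e,(J+zS_j)^{\otimes L}G_v\big\rangle.$$
It is a polynomial in $z$, with $\Lambda_{j,1/p}(F,G)=\mathbb E_{\mu_j}[FG]$ and $\Lambda_{j,0}(F,G)=\mathbb E_{\mu_*}[FG]$.

The next lemma is the decoding step: a single product that violates the Gaussian bounds yields a good labeling. We state it for a whole interval of $z$, which will matter for quantum protocols.

**Lemma 3.4.** *For every $\eta>0$ there is $\delta=\delta(p,\eta)>0$ such that the following holds if $\mathrm{val}(\mathcal G)\le\delta$. Let $F,G$ take values in $[0,1]$, let $j\in\mathbb F_p$, and let $z\in[-\frac12,\frac12]$. With $\rho=16|z|/9$ and $\theta_e=\mathbb EF_e\cdot\mathbb EG_v$,*
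$$\mathbb E_e\,\theta_e^{1/(1-\rho)}-\eta\le\Lambda_{j,z}(F,G)\le\mathbb E_e\,\theta_e^{1/(1+\rho)}+\eta.$$

*Proof.* Let $\xi_e=\sum_i\mathrm{Inf}_i(\widetilde{F_e})\,\mathrm{Inf}_i(\widetilde{G_v})$. We first show that $\mathbb E_e\xi_e\le d\delta$. Let $F_{u,S}$, for $S\subseteq[K]$, be the components of $F(u,\cdot)$ on $\Sigma^K$, and put
$$q_u(a)=\frac1d\sum_{S\ni a}(9/16)^{|S|/d}\|F_{u,S}\|^2.$$
Then $\sum_aq_u(a)\le1$. The component of $F_e$ on $S'\subseteq[L]$ is the sum of the $F_{u,S}$ with $\pi_e(S)=S'$, and $|\pi_e(S)|\ge|S|/d$. Hence
$$\mathrm{Inf}_i(\widetilde{F_e})\le d\sum_{a\in\pi_e^{-1}(i)}q_u(a).$$
Label the vertices independently, giving $u$ the label $a$ with probability at least $q_u(a)$, and $v$ the label $i$ with probability at least $\mathrm{Inf}_i(\widetilde{G_v})$. Edge $e$ is satisfied with probability at least $\xi_e/d$, which proves the claim.

Let $\eta'>0$, and let $\tau$ be given by Theorem 2.4 with accuracy $\eta'$ for both $\Omega$ and $\Gamma$. Fix $e$ and write $\mathcal T=(J+zS_j)^{\otimes L}$. Let $I$ be the set of coordinates whose influence on $\widetilde{F_e}$ or $\widetilde{G_v}$ exceeds $\tau$, so that $|I|\le2/\tau$. Let $F',G'$ be obtained from $F_e,G_v$ by averaging over the coordinates in $I$. They take values in $[0,1]$, their means are unchanged, and all influences of $\widetilde{F'}$ and $\widetilde{G'}$ are at most $\tau$.

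The operator $\mathcal T$ maps components on $S$ to components on $S$, with norm at most $|z|^{|S|}\le(9/16)^{|S|}$. Averaging removes exactly the components that meet $I$. By Cauchy–Schwarz,
$$|\langle F_e,\mathcal TG_v\rangle-\langle F',\mathcal TG'\rangle|\le\sum_{i\in I}\sqrt{\mathrm{Inf}_i(\widetilde{F_e})\,\mathrm{Inf}_i(\widetilde{G_v})}\le\sqrt{2\xi_e/\tau}. \tag{4}$$

Choose the nonconstant basis functions on $\Omega$ and $\Gamma$ from a singular value decomposition of $S_j$, with singular values $\sigma_s\le1$. In each coordinate, give the Gaussians that replace the $s$th basis functions correlation $(16z/9)\sigma_s$. Any unmatched Gaussians are independent. Comparing expansions shows that the Gaussian versions of $\widetilde{F'}$ and $\widetilde{G'}$ have inner product exactly $\langle F',\mathcal TG'\rangle$.

Truncating both versions to $[0,1]$ changes this inner product by at most $2\eta'$, and changes each mean by at most $\eta'$. Theorem 2.5 applies to the truncations. The functions $\theta\mapsto\theta^\gamma$, for $\gamma\in[\frac12,9]$, are equicontinuous on $[0,1]$. So for $\eta'$ small enough in terms of $\eta$,
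$$\theta_e^{1/(1-\rho)}-\eta/2\le\langle F',\mathcal TG'\rangle\le\theta_e^{1/(1+\rho)}+\eta/2.$$
Finally, the average of (4) over $e$ is at most $\sqrt{2d\delta/\tau}$, which is at most $\eta/2$ for small $\delta$. ∎

For the rest of the paper, set
$$n_0=(2p+1)^{4^p},\qquad\eta=\frac1{2n_0^2},\qquad\delta=\delta(p,\eta). \tag{5}$$
These depend only on $p$. **All remaining lemmas assume that $\mathrm{val}(\mathcal G)\le\delta$.** The first consequence is that a product gives comparable mass to every address.

**Lemma 3.5.** *For all $j$ and all $F,G$ with values in $[0,1]$,*
$$\tfrac12\mathbb E_{\mu_*}[FG]-2^{-p/4}\le\mathbb E_{\mu_j}[FG]\le2\,\mathbb E_{\mu_*}[FG]+2^{-p/4}.$$

*Proof.* Apply Lemma 3.4 with $z=1/p$, so that $1/(1-\rho)\le1+4/p$ and $1/(1+\rho)\ge1-2/p$. For $\theta\in[0,1]$, splitting into cases at $2^{-p/4}$ and at $2^{-p/2}$ respectively gives
$$\theta^{1+4/p}\ge\tfrac12\theta-\tfrac12 2^{-p/4},\qquad\theta^{1-2/p}\le2\theta+2\cdot2^{-p/2}.$$
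Now use $\mathbb E_e\theta_e=\mathbb E_{\mu_*}[FG]$ and $\eta\le2^{-p}$. ∎

We next bring in the cells. Fix a valid certificate $\mathrm{cert}(j,x,y)$ whenever one exists. Define two distributions on the inputs of $f_{\mathcal G}$. Both pick $j$ uniformly and then $(x,y)\sim\mu_j$.

- Under $\nu_0$, the arrays $A,B$ are independent and uniform.
- Under $\nu_1$, they are uniform subject to $A_j+B_j=\mathrm{cert}(j,x,y)$.

The distribution $\nu_1$ is supported on 1-inputs. Since $W\ge p$,
$$\nu_0(f_{\mathcal G}=1)\le pW2^{-m}\le2^{-p}. \tag{6}$$
Let $\nu_0'$ be $\nu_0$ conditioned on $f_{\mathcal G}=0$, and let $\epsilon_0=e^{-p/512}$.

A large rectangle can noticeably constrain only a small fraction of the cells. By Lemma 3.5, it cannot arrange for the addressed cell to be among them. This gives a corruption bound.

**Lemma 3.6.** *Every rectangle $\mathcal R=\mathcal A\times\mathcal B$ satisfies $\nu_1(\mathcal R)\ge\frac34\nu_0'(\mathcal R)-9\epsilon_0$.*

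*Proof.* Let $F(x)=\Pr_A[(x,A)\in\mathcal A]$. Let $q_{x,j}$ be the density of $A_j$, relative to the uniform measure, conditioned on that event. (Take $q_{x,j}=1$ if $F(x)=0$.) Its total variation distance from uniform is $s_j(x)=\mathbb E_a(1-q_{x,j}(a))_+$. Define $G(y)$, $q'_{y,j}$ and $s_j'(y)$ in the same way for Bob.

We have $\nu_0(\mathcal R)=\mathbb E_j\mathbb E_{\mu_j}[FG]$. Since $qq'\ge1-(1-q)_+-(1-q')_+$ for $q,q'\ge0$,
$$\begin{aligned}\nu_1(\mathcal R)&=\mathbb E_j\mathbb E_{\mu_j}\Big[FG\cdot\mathbb E_a\,q_{x,j}(a)\,q'_{y,j}\big(a+\mathrm{cert}(j,x,y)\big)\Big]\\&\ge\nu_0(\mathcal R)-\mathbb E_j\mathbb E_{\mu_j}[Fs_jG]-\mathbb E_j\mathbb E_{\mu_j}[FGs_j'].\end{aligned} \tag{7}$$

Subadditivity of entropy and Pinsker's inequality give $\sum_j2s_j(x)^2\le\ln(1/F(x))$. Thus $\mathbb E_js_j(x)\le1/32$ whenever $F(x)\ge\epsilon_0$, and so $F\cdot\mathbb E_js_j\le F/32+\epsilon_0$ everywhere.

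Apply the upper bound of Lemma 3.5 to each pair $(Fs_j,G)$, and then its lower bound to $(F,G)$. As $2^{-p/4}\le\epsilon_0$, we get
$$\mathbb E_j\mathbb E_{\mu_j}[Fs_jG]\le\tfrac1{16}\mathbb E_{\mu_*}[FG]+3\epsilon_0\le\tfrac18\nu_0(\mathcal R)+4\epsilon_0.$$
The last term of (7) is bounded in the same way. Hence $\nu_1(\mathcal R)\ge\frac34\nu_0(\mathcal R)-8\epsilon_0$, and (6) completes the proof. ∎

*Proof of Theorem 3.1.* Part 1 is Lemma 3.2. For part 2, take a protocol of cost $k$. Sum Lemma 3.6 over the rejecting rectangles of each deterministic tree, and average over the coins. This gives $\frac13\ge\frac34\cdot\frac23-9\cdot2^k\epsilon_0$, so $k=\Omega(p)$. ∎

### 3.2 Quantum protocols

The same matrix is hard for quantum communication.

**Theorem 3.7.** *If $\mathrm{val}(\mathcal G)\le\delta$, with $\delta$ as in (5), then $\mathsf Q(f_{\mathcal G})=\Omega(p^{1/5})$.*

Granting this, the main result follows.

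*Proof of Theorem 1.1.* Given a large $k$, choose a prime $p$ between $2^{k/(2d+8)}$ and twice that number. Take $\delta$ from (5), and then take $K,L,\Delta$ from Lemma 2.3. The map $\mathcal G\mapsto f_{\mathcal G}$ runs in polynomial time. If $\mathcal G$ is satisfiable, the protocol of Lemma 3.2 has cost at most $k$. If $\mathrm{val}(\mathcal G)\le\delta$, Theorems 3.1 and 3.7 give both lower bounds with $c=1/(6(2d+8))$. ∎

#### 3.2.1 Proof of Theorem 3.7

We first show that a bounded matrix of low rank cannot detect the address. Such a matrix is close to a nonnegative combination of at most $n_0^2$ rectangles. That number is very large, but it depends only on $p$, and (5) was chosen to absorb it.

**Lemma 3.8.** *Let $k\le p$, and let $P:\mathcal X\times\mathcal Y\to[0,1]$ have rank at most $4^k$. Then for every $j$,*
$$|\mathbb E_{\mu_j}P-\mathbb E_{\mu_*}P|=O(\vartheta),\qquad\text{where }\vartheta=\frac{k+\log p}{p}.$$

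*Proof.* In the maximum norm, the rows of $P$ lie in the unit ball of a space of dimension at most $4^p$. By a volume argument, at most $n_0$ of them form a $1/p$-net of all the rows. Replace every row by a nearest net row, and then do the same for the columns.

The resulting matrix $P'$ has rank at most $4^k$ and differs from $P$ by at most $2/p$ in each entry. It has the form $\sum_{a,b}c_{ab}F_a\otimes G_b$ with $c_{ab}\in[0,1]$, where $(F_a)$ and $(G_b)$ are the indicators of partitions of $\mathcal X$ and $\mathcal Y$ into at most $n_0$ parts. Consider the real polynomial
$$\varphi(z)=\sum_{a,b}c_{ab}\Lambda_{j,z}(F_a,G_b).$$
It satisfies $\varphi(1/p)=\mathbb E_{\mu_j}P'$ and $\varphi(0)=\mathbb E_{\mu_*}P'$. We bound it in two ways.

For real $|z|\le1/2$, the numbers $\Lambda_{j,z}(F_a,G_b)$ sum to $\Lambda_{j,z}(1,1)=1$, and each is at least $-\eta$ by Lemma 3.4. Hence $|\varphi(z)|\le1+2\eta n_0^2=2$.

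For complex $|z|\le1$, the operator $(J+zS_j)^{\otimes L}$ is a contraction. For each edge $(u,v)$, view the corresponding block of $P'$ as a function on $\Omega^L\times\Gamma^L$. It has $L^2$ norm at most 1 and rank at most $4^k$, so its singular values sum to at most $2^k$. By bilinearity, $|\varphi(z)|\le2^k$. Cauchy's estimate then bounds every coefficient of $\varphi$ by $2^k$.

Let $\varphi_D$ be the truncation of $\varphi$ to degree $D=k+\lceil\log p\rceil$. On $[-\frac12,\frac12]$ we have $|\varphi-\varphi_D|\le2^{k-D}\le1/p$, and so $|\varphi_D|\le3$. Bernstein's inequality for polynomials gives
$$|\varphi_D'(z)|\le\frac{3D}{\sqrt{1/4-z^2}}\le7D\qquad\text{for }|z|\le\tfrac14.$$
Therefore $|\varphi(1/p)-\varphi(0)|\le(7D+1)/p$. Passing back from $P'$ to $P$ costs at most $4/p$. ∎

Now fix a quantum protocol on the inputs of $f_{\mathcal G}$, of cost $k\le p$ and with no shared randomness. Run it with all cells in uniform superposition, using the cell registers only as controls. Let $\Psi_t(x,y)$ be the state after $t$ steps. The registers $A$ belong to Alice and the registers $B$ to Bob, so this state has the form (1).

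For given $(j,x,y)$, write
$$\Psi_t(x,y)=2^{-m}\sum_{a,b}|a\rangle_{A_j}|b\rangle_{B_j}\Psi_t^{a,b}.$$
Thus $\Psi_t^{a,b}$ is the state of the run in which cell $j$ is fixed to $(a,b)$. Let $\sigma_t^{a,b}$ be Bob's reduced state in that run.

The next lemma says that Bob learns little about Alice's share of the addressed cell. He learns little about an average cell, and Alice's state is nearly independent of the address.

**Lemma 3.9.** *Let $j$ be uniform, let $(x,y)\sim\mu_j$, and let $a,a',b$ be independent and uniform. For every $t\le k$,*
$$\mathbb E\,\|\sigma_t^{a,b}-\sigma_t^{a',b}\|_1=O(\sqrt\vartheta).$$
*The same holds with the players exchanged.*

*Proof.* For $i\in\mathbb F_p\cup\{*\}$, define
$$\Theta_x^i=\sum_y\sqrt{\mu_i(y\mid x)}\;\Psi_t(x,y)\otimes|y\rangle,$$
where the new register belongs to Bob. Let $\rho_x^i$ be Alice's reduced state.

Fix $j$, and let Alice measure the projector onto the positive part of $\rho_x^j-\rho_x^*$. Her acceptance probability $P(x,y)$ on $\Psi_t(x,y)$ has rank at most $4^k$. Since $x$ has the same marginal under $\mu_j$ and $\mu_*$, Lemma 3.8 gives
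$$\tfrac12\mathbb E_x\|\rho_x^j-\rho_x^*\|_1=\mathbb E_{\mu_j}P-\mathbb E_{\mu_*}P=O(\vartheta). \tag{8}$$

For a pure state $\Theta$, measure $A_j$ and consider the joint state of the outcome and Bob's registers. Let $\ell_j(\Theta)$ be its distance, in trace norm, from the product of the uniform distribution and Bob's reduced state. This quantity is invariant under unitaries on Bob's side, and $|\ell_j(\Theta)-\ell_j(\Theta')|\le4\|\Theta-\Theta'\|$. By (2),
$$\ell_j(\Theta_x^j)\le\ell_j(\Theta_x^*)+4\|\rho_x^j-\rho_x^*\|_1^{1/2}. \tag{9}$$

By (1), the state $\Theta_x^*$ has Schmidt rank at most $2^k$, so Bob's side has entropy at most $k$. After measurement, the cells $A_j$ are independent and uniform. Hence $\sum_jI(A_j;\mathrm{Bob})\le I(A;\mathrm{Bob})\le k$. The quantum Pinsker inequality yields $\mathbb E_j\ell_j(\Theta_x^*)\le\sqrt{2k/p}$. With (8) and (9), this gives $\mathbb E_{j,x}\ell_j(\Theta_x^j)=O(\sqrt\vartheta)$.

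Finally, let Bob measure $y$ and $B_j$ in $\Theta_x^j$. The outcomes are independent of $A_j$, and measurement cannot increase the trace norm. Therefore
$$\mathbb E_{y,a,b}\big\|\sigma_t^{a,b}-\mathbb E_{a''}\sigma_t^{a'',b}\big\|_1\le\ell_j(\Theta_x^j).$$
The triangle inequality proves the claim. The argument used only Lemma 3.8 and the equality of marginals, so it applies with the players exchanged. ∎

Lemma 3.9 concerns independent shares. A cut-and-paste argument passes to the correlated shares of $\nu_1$.

*Proof of Theorem 3.7.* Suppose that $f_{\mathcal G}$ has a protocol of cost $k\le p$. By (6), we can fix its shared randomness so that its acceptance probabilities under $\nu_1$ and $\nu_0$ differ by at least $1/4$.

Draw $j$ uniformly, $(x,y)\sim\mu_j$, and $a,a',b'$ independently and uniformly. Set $b=a+\mathrm{cert}(j,x,y)$. Given $(j,x,y)$, each of the triples $(a,a',b')$ and $(a',b,b')$ is independent and uniform. By (2) and Lemma 3.9, we can choose unitaries $U_t$ on Alice's registers and $V_t$ on Bob's registers at time $t$, depending on the sample, so that
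$$\alpha_t=\|U_t\Psi_t^{a',b'}-\Psi_t^{a,b'}\|,\qquad\beta_t=\|V_t\Psi_t^{a',b'}-\Psi_t^{a',b}\|$$
both have expectation $O(\vartheta^{1/4})$.

Put $\gamma_t=\|U_tV_t\Psi_t^{a',b'}-\Psi_t^{a,b}\|$. At time 0 the four states coincide, so taking $U_0,V_0$ to be the identity gives $\alpha_0=\beta_0=\gamma_0=0$. Since $U_t$ and $V_t$ commute,
$$\|V_t\Psi_t^{a,b'}-\Psi_t^{a,b}\|\le\alpha_t+\gamma_t. \tag{10}$$

Suppose Alice acts in step $t+1$; the other case is symmetric. Her unitary does not depend on Bob's share and commutes with $V_t$. So (10) and the equation defining $\beta_t$ remain true when $\Psi_t$ is replaced by $\Psi_{t+1}$. Also, $U_{t+1}$ acts on a subset of her time-$t$ registers, so it too commutes with $V_t$. We obtain
$$\Psi_{t+1}^{a,b}\approx V_t\Psi_{t+1}^{a,b'}\approx U_{t+1}V_t\Psi_{t+1}^{a',b'}\approx U_{t+1}\Psi_{t+1}^{a',b}\approx U_{t+1}V_{t+1}\Psi_{t+1}^{a',b'},$$
with errors at most $\alpha_t+\gamma_t$, $\alpha_{t+1}$, $\beta_t$ and $\beta_{t+1}$, in that order. Thus $\gamma_{t+1}\le\gamma_t+\alpha_t+\beta_t+\alpha_{t+1}+\beta_{t+1}$, and $\mathbb E\gamma_k=O(k\vartheta^{1/4})$.

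Say Alice makes the final measurement; again the other case is symmetric. The unitary $V_k$ does not affect her outcome. By (10), her acceptance probabilities on $\Psi_k^{a,b}$ and $\Psi_k^{a,b'}$ differ by at most $\alpha_k+\gamma_k$. Their expectations are the acceptance probabilities under $\nu_1$ and $\nu_0$, respectively.

It follows that $k\vartheta^{1/4}=\Omega(1)$. That is, $k^4(k+\log p)=\Omega(p)$, and so $k=\Omega(p^{1/5})$. ∎

## 4 Hardness for high-cost and private-coin protocols

To raise the cost, we take a disjunction of independent copies:
$$f^{\vee t}\big((x_1,\dots,x_t),(y_1,\dots,y_t)\big)=\bigvee_{i=1}^tf_{\mathcal G}(x_i,y_i).$$
In this section, $x$ and $y$ denote entire inputs of $f_{\mathcal G}$, cells included.

### 4.1 Proof of Theorem 1.2

The main point is that the corruption bound of Lemma 3.6 also bounds information cost, which adds up over the copies.

**Lemma 4.1.** *If $\mathrm{val}(\mathcal G)\le\delta$, then $\mathsf R(f^{\vee t})=\Omega(tp)$ for every $t\ge1$.*

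*Proof.* Take a protocol for $f^{\vee t}$ with error $0.01$ and cost $k=O(\mathsf R(f^{\vee t}))$. Let $(X_i,Y_i)$, for $i\in[t]$, be independent samples from $\nu_0'$.

*A protocol for one copy.* On input $(x,y)$, the players publicly sample a uniform $i\in[t]$ along with $X_{<i}$ and $Y_{>i}$. They privately sample the missing halves of those pairs, put $(x,y)$ in position $i$, and run the protocol. The other positions hold 0-inputs, so this computes $f_{\mathcal G}$ with error $0.01$ on every input.

Let $\Pi$ be the transcript of the original protocol, including its public coins. Under $\nu_0'$, the internal information cost of the new protocol is
$$\mathcal I=\frac1t\sum_i\Big(I(\Pi;Y_i\mid X_{\le i},Y_{>i})+I(\Pi;X_i\mid Y_{\ge i},X_{<i})\Big).$$
By independence of the copies, also conditioning on $X_{>i}$ in the first term and on $Y_{<i}$ in the second can only increase them. The chain rule then gives $\mathcal I\le2k/t$. It remains to prove that $\mathcal I=\Omega(p)$.

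*Typical transcripts.* Let $\tau$ range over the transcripts of the new protocol, including all public coins. We may assume there are finitely many. Their probabilities factor as $\Pr[\tau\mid x,y]=a_\tau(x)b_\tau(y)$ with nonnegative factors. Define
$$\bar b_\tau(x)=\mathbb E_{\nu_0'}[b_\tau(y)\mid x],\qquad\bar a_\tau(y)=\mathbb E_{\nu_0'}[a_\tau(x)\mid y],$$
using an arbitrary conditional distribution for inputs of probability zero. Then $\sum_\tau a_\tau(x)\bar b_\tau(x)=\sum_\tau\bar a_\tau(y)b_\tau(y)=1$, and
$$\mathcal I=\mathbb E\log\frac{b_\tau(y)}{\bar b_\tau(x)}+\mathbb E\log\frac{a_\tau(x)}{\bar a_\tau(y)}.$$
The negative part of a log-likelihood ratio has expectation at most 1. Set $H=2^{100(\mathcal I+2)}$. By Markov's inequality, both ratios are at most $H$ with probability at least $0.99$ under $\nu_0'$.

*A random rectangle.* Give the space $\{\text{rejecting }\tau\}\times[0,\infty)^2$ the product of counting and Lebesgue measure. Define
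$$\begin{aligned}D_x&=\{(\tau,s,s'):s\le a_\tau(x),\ s'\le H\bar b_\tau(x)\},\\D'_y&=\{(\tau,s,s'):s\le H\bar a_\tau(y),\ s'\le b_\tau(y)\}.\end{aligned}$$
Each has measure at most $H$. Let $o(x,y)$ be the measure of $D_x\cap D_y'$. A rejecting transcript contributes at most $a_\tau(x)b_\tau(y)$ to it, with equality when both ratios are at most $H$. Therefore
$$o\le1,\qquad\mathbb E_{\nu_1}o\le0.01,\qquad\mathbb E_{\nu_0'}o\ge0.98.$$

Sample a Poisson point process of intensity $\lambda=1/(100H^2)$ on this space. Let $\mathcal R$ be the rectangle of pairs $(x,y)$ for which both $D_x$ and $D'_y$ contain a point. Membership requires either a point in the intersection, or a point in each of the two disjoint differences. Hence
$$\lambda(o-0.01)\le1-e^{-\lambda o}\le\Pr[(x,y)\in\mathcal R]\le\lambda o+(\lambda H)^2=\lambda(o+0.01).$$
Taking expectations in Lemma 3.6 gives $0.02\lambda\ge\frac34\cdot0.97\lambda-9\epsilon_0$. Thus $\lambda\le13\epsilon_0$, which means that $\mathcal I=\Omega(p)$. ∎

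*Proof of Theorem 1.2.* Map the formula to a game $\mathcal G$ using Lemma 2.3, with $\delta$ as in (5). Let $f_{\mathcal G}$ have size $N_0\times N_0$, set $t=\lceil(\log N_0)^{1/\epsilon}\rceil$, and output $f^{\vee t}$. Its side length $N=N_0^t$ is quasipolynomial. Also $\log N\le t^{1+\epsilon}$, so $t\ge(\log N)^{1-\epsilon}$.

Suppose $\mathcal G$ is satisfiable. The players go through the copies in order, repeating the protocol of Lemma 3.2 on the current copy until it rejects. They reject if all copies are cleared within $6t$ runs, and accept otherwise. A copy of value 1 is never cleared. If all copies have value 0, the expected number of runs is at most $3t/2$, so the error is at most $1/4$.

Thus $\mathsf R(f^{\vee t})=O(t\log p)$. Newman's theorem gives $\mathsf R^{\rm priv}(f^{\vee t})\le b$, where $b=C_0t\log p$ for an absolute constant $C_0\ge1$.

If instead $\mathrm{val}(\mathcal G)\le\delta$, Lemma 4.1 gives $\mathsf R(f^{\vee t})=\Omega(tp)$. This is at least $Cb$ when the constant $p$ is large enough. ∎

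## 5 Future research

Our results leave three natural questions. First, does Theorem 1.1 extend to protocols with unlimited prior entanglement? Our proof uses the rank bound that follows from (1), which fails in that model. Second, can the reduction of Theorem 1.2 be made polynomial? That would give NP-hardness for private coins, for which we have only quasipolynomial reductions. Finally, our exponential gap occurs at constant cost, while at high cost we obtain an arbitrary constant factor. It would be interesting to know whether it is hard to distinguish $\mathsf R(f)=O(\log\log N)$ from $\mathsf R(f)=(\log N)^{\Omega(1)}$.

## References

[ABB+16] A. Anshu, A. Belovs, S. Ben-David, M. Göös, R. Jain, R. Kothari, T. Lee, M. Santha. Separations in communication complexity using cheat sheets and information complexity. FOCS 2016.

[ABG+17] A. Anshu, S. Ben-David, A. Garg, R. Jain, R. Kothari, T. Lee. Separating quantum communication and approximate rank. CCC 2017.

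[ABK16] S. Aaronson, S. Ben-David, R. Kothari. Separations in query complexity using cheat sheets. STOC 2016.

[AKS24] I. Anagnostides, A. Kalavasis, T. Sandholm. Barriers to welfare maximization with no-regret learning. arXiv, 2024.

[ALM+98] S. Arora, C. Lund, R. Motwani, M. Sudan, M. Szegedy. Proof verification and the hardness of approximation problems. J. ACM, 1998.

[BBC+19] D. Boneh, E. Boyle, H. Corrigan-Gibbs, N. Gilboa, Y. Ishai. Zero-knowledge proofs on secret-shared data via fully linear PCPs. CRYPTO 2019.

[BBCR10] B. Barak, M. Braverman, X. Chen, A. Rao. How to compress interactive communication. STOC 2010.

[BJKS04] Z. Bar-Yossef, T. S. Jayram, R. Kumar, D. Sivakumar. An information statistics approach to data stream and communication complexity. JCSS, 2004.

[Bor82] C. Borell. Positivity improving operators and hypercontractivity. Math. Z., 1982.

[BW12] M. Braverman, O. Weinstein. A discrepancy lower bound for information complexity. RANDOM 2012.

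[CGMS15] C. Canonne, V. Guruswami, R. Meka, M. Sudan. Communication with imperfectly shared randomness. ITCS 2015.

[CR12] A. Chakrabarti, O. Regev. An optimal lower bound on the communication complexity of Gap-Hamming-Distance. SIAM J. Comput., 2012.

[DMR09] I. Dinur, E. Mossel, O. Regev. Conditional hardness for approximate coloring. SIAM J. Comput., 2009.

[FMW26] Y. Fei, D. Minzer, S. Wang. On the hardness of 4-to-1 games with perfect completeness. arXiv:2610.12378.

[Gav26] D. Gavinsky. On the quantum communication complexity of total functions. arXiv:2608.18784.

[GHM25] S. Gaspers, T. Z. He, S. Mackenzie. NP-hardness and additive inapproximability of deterministic communication complexity. arXiv:2508.05597.

[GJPW17] M. Göös, T. S. Jayram, T. Pitassi, T. Watson. Randomized communication vs. partition number. ICALP 2017.

[HIL21] S. Hirahara, R. Ilango, B. Loff. Hardness of constant-round communication complexity. CCC 2021.

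[HIL25] S. Hirahara, R. Ilango, B. Loff. Communication complexity is NP-hard. arXiv:2507.10426.

[JRS03] R. Jain, J. Radhakrishnan, P. Sen. A lower bound for the bounded round quantum communication complexity of set disjointness. FOCS 2003.

[Kho02] S. Khot. On the power of unique 2-prover 1-round games. STOC 2002.

[KLL+12] I. Kerenidis, S. Laplante, V. Lerays, J. Roland, D. Xiao. Lower bounds on information complexity via zero-communication protocols and applications. FOCS 2012.

[Kre95] I. Kremer. Quantum communication. Master's thesis, Hebrew University, 1995.

[KW09] E. Kushilevitz, E. Weinreb. On the complexity of communication complexity. STOC 2009.

[LS09a] N. Linial, A. Shraibman. Learning complexity vs communication complexity. Combin. Probab. Comput., 2009.

[LS09b] N. Linial, A. Shraibman. Lower bounds in communication complexity based on factorization norms. Random Struct. Algorithms, 2009.

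[MOO10] E. Mossel, R. O'Donnell, K. Oleszkiewicz. Noise stability of functions with low influences: invariance and optimality. Ann. of Math., 2010.

[MR10] D. Moshkovitz, R. Raz. Two-query PCP with subconstant error. J. ACM, 2010.

[Nel73] E. Nelson. The free Markoff field. J. Funct. Anal., 1973.

[New91] I. Newman. Private vs. common random bits in communication complexity. Inform. Process. Lett., 1991.

[NT17] A. Nayak, D. Touchette. Augmented index and quantum streaming algorithms for DYCK(2). CCC 2017.

[Ope26] OpenAI. Perfect completeness for 2-to-1 games. Preprint, github.com/openai/math, September 2026.

[Raz03] A. Razborov. Quantum communication complexity of symmetric predicates. Izv. Math., 2003.

[Wat18] J. Watrous. *The Theory of Quantum Information.* Cambridge University Press, 2018.

[Yao79] A. C.-C. Yao. Some complexity questions related to distributive computing. STOC 1979.

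[Yao93] A. C.-C. Yao. Quantum circuit complexity. FOCS 1993.
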